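\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\check{\mathfrak g}}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\sH}{\mathsf H}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\pos}{\Lambda^{\mathrm{pos}}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\MHM}{MHM}
\DeclareMathOperator{\Ad}{Ad}
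\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\lcdef}{lcdef}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title[Local cohomology and affine Schubert varieties]{Local cohomology with support in spherical affine Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the local cohomology modules supported in a spherical Schubert variety of the affine Grassmannian, in all types, together with their weights. Their multiplicity spaces are the cohomology groups of explicit vector bundles on the flag variety of the Langlands dual group. We deduce a bound on their length that depends only on the group, formulas for the Lyubeznik numbers, and a closed formula for the local cohomological dimension when the non-zero coordinates of the coweight are at least the Coxeter number.
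\end{abstract}

\maketitle

\section{Introduction and Main Results}
Let $G$ be a simple complex group of adjoint type and of rank $r$, and let $\Gr$ be its affine Grassmannian. The orbits of $G(\C[[t]])$ in $\Gr$ are indexed by dominant coweights. We fix such a coweight $\lambda$, denote the orbit by $\Gr^\lambda$, its closure by $X_\lambda$, and its dimension by $d$. The projective varieties $X_\lambda$ are the \emph{spherical Schubert varieties}. Those of an arbitrary reductive group are products of these.

Embed $X_\lambda$ as a closed subvariety of codimension $c$ in a smooth variety $Z$. The local cohomology sheaves $\cH^n_{X_\lambda}(\cO_Z)$ are regular holonomic $\mathcal D_Z$-modules underlying mixed Hodge modules. They are governed by one intrinsic object. Namely, let $\omega_{X_\lambda}\in D^b\MHM(X_\lambda)$ be the dualizing complex, that is, the dual of the constant Hodge complex. Put $\cK_\lambda:=\omega_{X_\lambda}(-d)[-d]$. Then
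\begin{equation}\label{eq:loccoh}
    \cH^{c+k}_{X_\lambda}(\cO_Z)=\cH^k(\cK_\lambda)(-c).
\end{equation}
Our goal is to compute these modules.

\subsection{Recollection on local cohomology with Schubert support}
The problem of finding the composition factors of local cohomology supported in a Schubert variety was first solved for determinantal varieties. Raicu and Weyman treated generic, symmetric, and skew-symmetric matrices in~\cite{RW14,RW16}. For generic matrices, L\H orincz and Raicu found the Lyubeznik numbers~\cite{LR} and Perlman found the mixed Hodge structure~\cite{Per24}. Recently Perlman extended the calculation of local cohomology to the Schubert varieties in Grassmannians~\cite{Per26a} and in compact Hermitian symmetric spaces~\cite{Per26b}. For general Schubert varieties the problem is open, and we know of no earlier solution for the varieties $X_\lambda$.

Kazhdan--Lusztig theory gives only the alternating sum of the modules~\eqref{eq:loccoh}. For $X_\lambda$ this sum is computed by an identity of Libedinsky, Patimo, and Plaza in the spherical Hecke algebra~\cite{LPP}; see Proposition~\ref{pr:identity}. Our first theorem separates the cohomological degrees in that identity.

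\subsection{Local cohomology and the dual flag variety}
Let $\check G$ be the split group over $\Q$ Langlands dual to $G$, with Lie algebra $\fg$, maximal torus $T$, and Weyl group $W$. \emph{All roots and weights below are those of $\check G$.} Thus $\lambda$ is a dominant element of the weight lattice $\Lambda$. Let $\Phi\supset\Phi^+\supset\Pi$ be the sets of roots, positive roots, and simple roots. Put
\[
    N:=|\Phi^+|,\qquad \Psi:=\Phi^+-\Pi.
\]
Let $\hgt$ be the linear function equal to $1$ on $\Pi$. Then $d_\mu:=\dim\Gr^\mu=2\hgt\mu$.

Let $B\supset T$ be the Borel subgroup whose roots are \emph{negative}, let $\fb=\ft\oplus\fu$ be its Lie algebra, and set $\cB:=\check G/B$. A weight $\mu$ defines a line bundle $\cO(\mu)$ on $\cB$. If $\mu$ is dominant, then $H^0(\cB,\cO(\mu))$ is the irreducible representation $V_\mu$ with highest weight~$\mu$. Consider the vector bundle of rank $N-r$
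\[
    \cE:=\check G\times^B[\fu,\fu].
\]

Let $\Rep_\lambda$ be the category of finite dimensional representations of $\check G$ whose weights lie in $\lambda+\Z\Phi$. For dominant $\mu\in\lambda+\Z\Phi$, let $\cI_\mu$ be the Tate twist of the IC Hodge module of $X_\mu$ that has weight $d$. For $V\in\Rep_\lambda$ put
\[
    \cI(V):=\bigoplus_\mu\Hom_{\check G}(V_\mu,V)\otimes\cI_\mu.
\]

\begin{theorem}\label{th:main}
For every dominant $\lambda$ and all $k,j\in\Z$ we have
\[
    \gr^W_{d+2j}\cH^k(\cK_\lambda)\simeq
    \cI\bigl(H^{k-j}(\cB,\wedge^j\cE\otimes\cO(\lambda))\bigr)(-j),
    \qquad \gr^W_{d+2j+1}\cH^k(\cK_\lambda)=0.
\]
Moreover, there is an isomorphism of $\mathcal D_Z$-modules compatible with the Hodge filtrations
\[
    \cH^{c+k}_{X_\lambda}(\cO_Z)\simeq\bigoplus_{i+j=k}
    \cI\bigl(H^i(\cB,\wedge^j\cE\otimes\cO(\lambda))\bigr)(-c-j).
\]
\end{theorem}

\subsection{Formulas for the multiplicities}
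Let $n_{i,j}(\lambda,\mu)$ be the multiplicity of $V_\mu$ in $H^i(\cB,\wedge^j\cE\otimes\cO(\lambda))$. If $\mu$ is not dominant, we set $n_{i,j}(\lambda,\mu):=0$ and $\cI_\mu:=0$. For $J\subset\Phi^+$ let $\Sigma_J$ be the sum of the roots in $J$. For $\alpha\in\Pi$ put $\lambda_\alpha:=\langle\lambda,\alpha^\vee\rangle$. Let $h$ be the Coxeter number.

\begin{theorem}\label{th:explicit}
(i) The module $\bigoplus_n\cH^n_{X_\lambda}(\cO_Z)$ has length at most $2^{N-r}$. We have $n_{i,j}(\lambda,\mu)=0$ unless $i=j=0$ or $0\le i<j\le N-r$.

(ii) Assume that $\lambda_\alpha\ge h-3$ for all $\alpha\in\Pi$. Then $\cH^k(\cK_\lambda)$ is pure, and
\[
    \cH^k(\cK_\lambda)\simeq\bigoplus_{J\subset\Psi,\ |J|=k}\cI_{\lambda-\Sigma_J}(-k).
\]

(iii) For $\gamma\in\Z\Phi$, the number $n_{i,j}(\lambda,\lambda-\gamma)$ depends on $\lambda$ only through the numbers $\min(\lambda_\alpha,h)$, $\alpha\in\Pi$.
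\end{theorem}

Thus, for each $G$, a finite table describes the local cohomology for all $\lambda$.

\subsection{The local cohomological dimension}
Let $\lcdef(X_\lambda)$ be the largest $k$ with $\cH^k(\cK_\lambda)\ne0$. This is the \emph{local cohomological defect}. The local cohomological dimension of $X_\lambda$ in $Z$ is $c+\lcdef(X_\lambda)$; see~\cite{MP} for background. At least this many equations are needed to define $X_\lambda$ set-theoretically near a point of its closed orbit.

Let $N_\lambda$ be the number of positive roots orthogonal to $\lambda$. For $\lambda\ne0$ put
\[
    b_\lambda:=\min\Bigl\{\hgt\beta\ \Big|\ \beta\in\sum_{\alpha\in\Pi}\Z_{\ge1}\alpha,\quad
    \langle\beta,\alpha^\vee\rangle\le0\text{ for all $\alpha\in\Pi$ with }\lambda_\alpha=0\Bigr\}.
\]

\begin{theorem}\label{th:lcd}
Assume that $\lambda\ne0$ and that each $\lambda_\alpha$ is either zero or at least $h$. Then
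\[
    \lcdef(X_\lambda)=N+N_\lambda+r-2b_\lambda.
\]
\end{theorem}

The theorem applies to $m\lambda$ for every non-zero dominant $\lambda$ and every $m\ge h$. In the regular case it gives $N-r$. For $G=\mathrm{PGL}_n$ with $m\ge n\ge3$, it gives $(n-2)^2$ for $m$ times the highest root. For $m$ times the $a$-th fundamental weight, $a\le n/2$, it gives $(a-1)(n-a+1)$.

\subsection{The method and its limits}
We use the dictionary between complexes on $\Gr$ and equivariant modules over the functions on the dual nilpotent cone. It is due to Ginzburg~\cite{Gin95} and was developed in~\cite{ABG,BF}. We show that $\cK_\lambda$ corresponds to the sections of $\cO(\lambda)$ on a family of Hessenberg varieties. We then lift the minimal free resolution of this module to Hodge modules, where the weights prevent any cancellation between its terms.

Theorem~\ref{th:main} holds for all $\lambda$, but we do not evaluate the groups $H^i(\cB,\wedge^j\cE\otimes\cO(\lambda))$ in closed form for every $\lambda$ near the walls. We also do not decide whether the weight filtration of $\cH^k(\cK_\lambda)$ splits in the category of rational mixed Hodge modules.

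\subsection{Notation and conventions}
Sheaves and representations have rational coefficients. Geometric statements about $\check G$ are checked after extending scalars to~$\C$. We denote by $\pos$ the semigroup with zero generated by $\Pi$, and write $\nu\le\mu$ if $\mu-\nu\in\pos$. We put $2\rho:=\Sigma_{\Phi^+}$ and $\sigma:=\Sigma_\Pi$. The character of $V_\mu$ is $\chi_\mu$. For a graded representation $M$ we put $\ch M:=\sum_n\ch(M_n)q^n$.

\subsection{Organization of the paper}
Section~\ref{sect:Gr} collects the facts about $\Gr$ that we use. In Section~\ref{sect:Hess} we study the family of Hessenberg varieties. Theorem~\ref{th:main} is proved in Section~\ref{sect:main}. In Section~\ref{sect:explicit} we prove Theorems~\ref{th:explicit} and~\ref{th:lcd}, compute the Lyubeznik numbers, and give a closed answer for all varieties of symplectic lattices.

\section{Hodge modules on the affine Grassmannian}\label{sect:Gr}
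We work on the connected component of $\Gr$ containing $X_\lambda$. All complexes are bounded, supported on finitely many orbits, and constructible with respect to the orbits. The orbits $\Gr^\nu$ in this component are those with $\nu\in\lambda+\Z\Phi$, and $d_\nu\equiv d\pmod2$. Each of them is an affine bundle over a partial flag variety, so it is simply connected and has no odd cohomology. Let $j_\nu$ be its embedding into $\Gr$.

We write $\Rat$ for the functor from Hodge complexes to constructible complexes. It is conservative, and it is exact and faithful on mixed Hodge modules~\cite{Sai}. Put $\IC_\mu:=\Rat\,\cI_\mu$ and $\IC(V):=\Rat\,\cI(V)$. The notation $\Hom^n(\cF,\cF')$ always means the space of morphisms of degree $n$ between the underlying constructible complexes.

\subsection{The Satake category and the nilpotent cone}
The geometric Satake equivalence~\cite{MV} identifies $H^\bullet(\Gr,\IC(V))$ with $V$, the weight $\nu$ being placed in degree $2\hgt\nu$. The first Chern class of an ample line bundle acts by a principal nilpotent element
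\[
    e=\sum_{\alpha\in\Pi}e_\alpha,\qquad 0\ne e_\alpha\in\fg_\alpha.
\]
Let $\fg^e$ be its centralizer. Ginzburg's theorem says that for $V,V'\in\Rep_\lambda$ global cohomology gives an isomorphism
\begin{equation}\label{eq:Ginzburg}
    \Hom^\bullet(\IC(V),\IC(V'))\xrightarrow{\simeq}\Hom_{\fg^e}(V,V').
\end{equation}
See~\cite{Gin91,Gin95}, and also~\cite{YZ} and~\cite[Sect.~3]{AR}.

Let $\cN\subset\fg$ be the nilpotent cone. Put $R:=\Q[\fg]$ and $A:=\Q[\cN]$, graded by degree. By~\cite{Kos63}, $\cN$ is normal, the complement of the orbit of $e$ has codimension two, and the stabilizer of $e$ is the product of the center with a connected unipotent group. Hence evaluation at $e$ gives an isomorphism
\begin{equation}\label{eq:Kostant}
    \Hom_{A,\check G}(V\otimes A,V'\otimes A)\xrightarrow{\simeq}\Hom_{\fg^e}(V,V').
\end{equation}
Both isomorphisms respect composition, and degree $n$ in~\eqref{eq:Kostant} corresponds to degree $2n$ in~\eqref{eq:Ginzburg}. We denote by $\mathcal C$ the graded category with the objects of $\Rep_\lambda$ and with these spaces of morphisms.

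\subsection{Parity}
Call a complex $\cF$ \emph{$!$-even} if every $j_\nu^!\cF$ has cohomology only in degrees congruent to $d$ modulo $2$. Then $j_\nu^!\cF\simeq\bigoplus_n\Q[d_\nu-2n]^{\oplus c_{\nu,n}}$, and we put $c_\nu(\cF):=\sum_nc_{\nu,n}q^n$. The complex $\cK_\lambda$ is $!$-even, and
\begin{equation}\label{eq:costalkK}
    c_\nu(\cK_\lambda)=q^{\hgt(\lambda-\nu)}\text{ if }\nu\le\lambda,\qquad c_\nu(\cK_\lambda)=0\text{ otherwise}.
\end{equation}

For dominant $\nu$, let $W_\nu(q)$ be the Poincar\'e polynomial of the stabilizer of $\nu$ in $W$. The Hall--Littlewood polynomial is
\begin{equation}\label{eq:HL}
    P_\nu:=\frac1{W_\nu(q)}\sum_{w\in W}w(x^\nu C),\qquad
    C:=\prod_{\alpha\in\Phi^+}\frac{1-qx^{-\alpha}}{1-x^{-\alpha}}.
\end{equation}
The Kostka--Foulkes polynomials are defined by $\chi_\mu=\sum_{\nu\le\mu}m_\mu^\nu(q)P_\nu$, and $m_\mu^\mu=1$. By the theorem of Lusztig and Kato~\cite{Lus,Kat}, $\IC_\mu$ is $!$-even and
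\begin{equation}\label{eq:costalkIC}
    c_\nu(\IC_\mu)=m_\mu^\nu(q).
\end{equation}
By duality, the stalks of $\IC_\mu$ also lie in degrees congruent to $d$.

\begin{lemma}\label{lm:parity}
Let $\cF$ be $!$-even. Then $\Hom^n(\IC_\mu,\cF)=0$ for odd $n$, and
\[
    \sum_{\mu,n}\dim\Hom^{2n}(\IC_\mu,\cF)\,\chi_\mu q^n=\Bigl(\sum_\nu c_\nu(\cF)P_\nu\Bigr)\ch A.
\]
\end{lemma}
\begin{proof}
Denote the left hand side by $p(\cF)$. The complex $\cF$ is an iterated extension of the complexes $j_{\nu*}j_\nu^!\cF$. The spaces
\[
    \Hom^\bullet(\IC_\mu,j_{\nu*}j_\nu^!\cF)=\Hom^\bullet(j_\nu^*\IC_\mu,j_\nu^!\cF)
\]
vanish in odd degrees, so all the connecting maps are zero. This proves the first claim and gives $p(\cF)=\sum_\nu c_\nu(\cF)p_\nu$, where $p_\nu:=p(j_{\nu*}\Q[d_\nu])$. By~\eqref{eq:Ginzburg} and~\eqref{eq:Kostant} we have $p(\IC_\mu)=\chi_\mu\ch A$. Now~\eqref{eq:costalkIC} and unitriangularity give $p_\nu=P_\nu\ch A$.
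\end{proof}

In particular, $\Hom^1(\IC_\mu,\IC_\nu)=0$, so all our perverse sheaves are semisimple.

\subsection{Hodge structures on morphisms}
Let $\cF$ and $\cF'$ be Hodge complexes and let $a$ be the projection to the point. Then $\Hom^n(\cF,\cF')=H^n(a_*\mathcal Hom(\cF,\cF'))$ carries a mixed Hodge structure. Parts (ii) and (iii) of the next lemma are variants of results of Fedorov on the Satake category of Hodge modules~\cite[Props.~4.3 and~5.1]{Fed}.

\begin{lemma}\label{lm:Hodge}
(i) If $\Hom^{2j}(\cF,\cF')$ is a sum of copies of $\Q(-j)$, then each of its elements lifts to a morphism of Hodge complexes $\cF(-j)[-2j]\to\cF'$.

(ii) $\Hom^{2j}(\cI(V),\cI(V'))$ is a sum of copies of $\Q(-j)$.

(iii) A mixed Hodge module $\cF$ constructible with respect to the orbits is isomorphic to $\bigoplus_\mu H_\mu\otimes\cI_\mu$ for some mixed Hodge structures $H_\mu$.
\end{lemma}
\begin{proof}
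(i) By adjunction, such morphisms are the morphisms $\Q(-j)[-2j]\to a_*\mathcal Hom(\cF,\cF')$. The category of polarizable mixed Hodge structures has homological dimension one, so the target is the sum of its shifted cohomology groups.

(ii) The intersection cohomology of $X_\mu$ is a direct summand of the cohomology of a Bott--Samelson resolution. Hence $H^n(\Gr,\cI(V))$ is of Tate type and pure of weight $d+n$. The injective map~\eqref{eq:Ginzburg}, viewed as a map to $\Hom(H^\bullet(\Gr,\cI(V)),H^\bullet(\Gr,\cI(V')))$, is a morphism of mixed Hodge structures. The claim follows.

(iii) Put $H_\mu:=\Hom^0(\cI_\mu,\cF)$. Since $\Hom^n(\cI_\mu,\cF)=0$ for $n<0$, adjunction gives an evaluation morphism $\bigoplus_\mu H_\mu\otimes\cI_\mu\to\cF$. It becomes an isomorphism after applying $\Rat$, because $\Rat\,\cF$ is semisimple. Hence it is an isomorphism.
\end{proof}

\section{A family of Hessenberg varieties}\label{sect:Hess}
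\subsection{The family and its Koszul complex}
Consider the $B$-stable subspace
\[
    \sH:=\fb\oplus\bigoplus_{\alpha\in\Pi}\fg_\alpha\subset\fg.
\]
The Killing form identifies $(\fg/\sH)^*$ with $[\fu,\fu]$. For a parabolic subgroup $P\supset B$ put
\[
    Y_P:=P\times^B\sH\subset P/B\times\fg,\qquad Y:=Y_{\check G}.
\]
The variety $Y_P$ is smooth and is projective over $\fg$. We keep the notation $\cO(\mu)$ for the pullback of this line bundle to $Y_P$. The space $\Gamma(Y_P,\cO(\mu))$ is a finitely generated $R$-module, graded by the degree along $\sH$.

For $\alpha\in\Pi$, the projection $\sH\to\fg_\alpha$ defines a $P$-invariant section $s_\alpha$ of $\cO(\alpha)$ of degree one. The zero divisors $D_\alpha$ of these sections have simple normal crossings. The weight of $\det\sH^*$ is $2\rho-\sigma$, and the canonical bundle of $P/B$ is isomorphic to the restriction of $\cO(-2\rho)$. Thus the canonical bundle of $Y_P$ is isomorphic to $\cO(-\sigma)$.

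The following is an instance of the Kempf--Lascoux--Weyman method~\cite[Ch.~5]{Wey}.

\begin{lemma}\label{lm:Koszul}
Assume that $H^{>0}(Y_P,\cO(\mu))=0$. Then for all $p,j\in\Z$ we have
\[
    \Tor^R_p(\Gamma(Y_P,\cO(\mu)),\Q)_j=H^{j-p}(P/B,\wedge^j\cE\otimes\cO(\mu)).
\]
\end{lemma}
\begin{proof}
The subvariety $Y_P\subset P/B\times\fg$ is the zero scheme of a regular section of $\cE^*$, linear along $\fg$. Twist the Koszul resolution of $\cO_{Y_P}$ by $\cO(\mu)$, push it forward to $\fg$, and take the derived fiber at $0$. The Koszul differentials vanish on $P/B\times0$, and the formula follows.
\end{proof}

\begin{lemma}\label{lm:vanishing}
We have $H^{>0}(Y,\cO(\lambda))=0$.
\end{lemma}
\begin{proof}
Write $2\rho=\sum_{\alpha\in\Pi}k_\alpha\alpha$; all $k_\alpha$ are positive. For a small rational $\varepsilon>0$ put $\Delta:=\sum_\alpha(1-\varepsilon k_\alpha)D_\alpha$. The pair $(Y,\Delta)$ is klt, and $K_Y+\Delta$ has class $\cO(-2\varepsilon\rho)$. The class $\cO(\lambda+2\varepsilon\rho)$ is ample relative to $\fg$. Since $\fg$ is affine, it remains to apply the relative Kawamata--Viehweg vanishing theorem~\cite[Thm.~1-2-5]{KMM}.
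\end{proof}

\subsection{Restriction to the nilpotent cone}
Put $Y_\cN:=Y\times_{\fg}\cN$ and $M_\lambda:=\Gamma(Y_\cN,\cO(\lambda))$. We write $A\{j\}$ for the free $A$-module with a generator in degree~$j$.

\begin{proposition}\label{pr:M}
(i) The scheme $Y_\cN$ is integral, and the $\check G$-orbit of the point $[1,e]$ is dense in it.

(ii) The $A$-module $M_\lambda$ has a finite minimal equivariant free resolution whose $p$-th term is
\[
    \bigoplus_jT_{p,j}\otimes A\{j\},\qquad T_{p,j}:=H^{j-p}(\cB,\wedge^j\cE\otimes\cO(\lambda)).
\]
We have $T_{p,j}=0$ for $p<0$.
\end{proposition}
\begin{proof}
(i) The ideal of $\cN$ is generated by $r$ homogeneous invariants, whose only common zero in $\ft$ is the origin. Hence they form a regular sequence on every linear subspace of $\fg$ containing~$\ft$. Apply this to $\sH$ and to its hyperplanes $s_\alpha=0$. We see that $\sH\cap\cN$ is a complete intersection with no component inside these hyperplanes.

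The complement of the hyperplanes is $\Ad(T)(e+\fb)\simeq T_{\mathrm{ad}}\times(e+\fb)$. By~\cite[Thm.~1.2]{Kos78}, the adjoint quotient map is smooth on $e+\fb$ and its fibers there are orbits of the unipotent radical of $B$. Thus $\Ad(B)e$ is a reduced dense open subscheme of $\sH\cap\cN$. The latter scheme is Cohen--Macaulay, so it is integral. It remains to note that $Y_\cN=\check G\times^B(\sH\cap\cN)$.

(ii) The invariants form a regular sequence on $Y$. By Lemma~\ref{lm:vanishing}, their Koszul complex gives
\[
    R\Gamma(Y_\cN,\cO(\lambda))=\Gamma(Y,\cO(\lambda))\otimes^L_RA.
\]
The left hand side lies in non-negative degrees and the right hand side lies in non-positive degrees. Hence both are equal to $M_\lambda$. Now tensor the minimal equivariant $R$-free resolution of $\Gamma(Y,\cO(\lambda))$ with $A$ and use Lemma~\ref{lm:Koszul}.
\end{proof}

\subsection{The character of $M_\lambda$}
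By Proposition~\ref{pr:M}(ii) and the Weyl character formula, $\ch M_\lambda=F_\lambda\ch A$, where
\[
    F_\lambda:=\sum_{w\in W}w\left(x^\lambda\frac{\prod_{\alpha\in\Psi}(1-qx^{-\alpha})}{\prod_{\alpha\in\Phi^+}(1-x^{-\alpha})}\right).
\]
The next identity is due to Libedinsky, Patimo, and Plaza~\cite{LPP}. We include a short proof. Recall that the weights of $V_\rho$ are the weights $\rho-\Sigma_J$ with $J\subset\Phi^+$.

\begin{proposition}\label{pr:identity}
We have $F_\lambda=\sum_{\nu\le\lambda}q^{\hgt(\lambda-\nu)}P_\nu$, the sum being over dominant $\nu$.
\end{proposition}
\begin{proof}
If $\chi_\mu$ occurs in $F_\lambda$, then $\mu+\rho=w\lambda+w(\rho-\Sigma_J)$ for some $w$ and $J$. Hence $\mu\le\lambda$, and $F_\lambda$ is a combination of the $P_\nu$ with $\nu\le\lambda$.

Let the bar denote the involution $x^\mu\mapsto x^{-\mu}$. Let $(f,g)$ be $|W|^{-1}$ times the constant term of $f\bar g/(C\bar C)$, expanded in powers of $q$. Then $(P_\mu,P_\nu)=\delta_{\mu\nu}/W_\nu(q)$; see~\cite[Sect.~10]{Mac}. Since
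\[
    F_\lambda=\sum_ww\Bigl(x^\lambda C\prod_{\alpha\in\Pi}(1-qx^{-\alpha})^{-1}\Bigr),
\]
we get
\[
    (F_\lambda,P_\nu)=\sum_{\gamma\in\pos}q^{\hgt\gamma}\cdot\bigl(\text{the coefficient of $x^{\lambda-\gamma}$ in }P_\nu/C\bigr).
\]
For $\nu\le\lambda$, all the exponents in $P_\nu/C$ lie in $\lambda-\pos$. So this sum is the value of $x^{-\lambda}P_\nu/C$ at the point where $x^{-\alpha}=q$ for all $\alpha\in\Pi$. For $w\ne1$, the numerator of $w(C)$ has a factor $1-qx^\alpha$ with $\alpha\in\Pi$, so $w(C)$ vanishes at this point. Only the term $w=1$ of~\eqref{eq:HL} survives, and the value is $q^{\hgt(\lambda-\nu)}/W_\nu(q)$.
\end{proof}

\section{The dualizing complex}\label{sect:main}
\subsection{Models of modules}
All $A$-modules in this section are graded and $\check G$-equivariant, with graded pieces in $\Rep_\lambda$. Such a module $M$ defines a contravariant functor $V\mapsto\Hom_{\check G}(V,M)=\Hom_{A,\check G}(V\otimes A,M)$ on $\mathcal C$. A Hodge complex $\cF$ defines the contravariant functor $V\mapsto\Hom^\bullet(\cI(V),\cF)$ on the same category.

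\begin{definition}
We say that $\cF$ is a \emph{model} of $M$ if for all $V$ and $n$ the space $\Hom^{2n+1}(\cI(V),\cF)$ is zero, the Hodge structure $\Hom^{2n}(\cI(V),\cF)$ is a sum of copies of $\Q(-n)$, and we are given isomorphisms of vector spaces
\[
    \Hom^{2n}(\cI(V),\cF)\simeq\Hom_{\check G}(V,M_n)
\]
compatible with all the morphisms of $\mathcal C$.
\end{definition}

By~\eqref{eq:Ginzburg}, \eqref{eq:Kostant}, and Lemma~\ref{lm:Hodge}(ii), the complex $\cI(V)(-j)[-2j]$ is a model of $V\otimes A\{j\}$.

\begin{proposition}\label{pr:model}The complex $\cK_\lambda$ is a model of $M_\lambda$, and the natural map $\tau\colon V_\lambda\otimes A\to M_\lambda$ is surjective.
\end{proposition}
\begin{proof}
Let $u\colon\cI_\lambda\to\cK_\lambda$ be dual, up to twist, to the canonical morphism of Hodge complexes $\Q_{X_\lambda}[d]\to\cI_\lambda$ (see~\cite[Sect.~4.5]{Sai}). For $V\in\Rep_\lambda$, the morphisms $u$ and $\tau$ induce maps
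\[
    \Hom^\bullet(\cI(V),\cK_\lambda)\xleftarrow{\ u_V\ }\Hom_{\fg^e}(V,V_\lambda)\xrightarrow{\ \tau_V\ }\Hom_{\check G}(V,M_\lambda).
\]
Let $\ell\colon V_\lambda\to\Q$ be a projection onto the highest weight line.

\emph{Step 1: $u_V$ is surjective.} The morphism $\Q_{X_\lambda}[d]\to\IC_\lambda$ is injective on the cohomology of the stalks. Dually, $j_\nu^!u$ is surjective on cohomology sheaves. The source and the target of $u$ are $!$-even, so the complex $\mathrm{Cone}(u)[-1]$ is $!$-even too. The surjectivity follows from Lemma~\ref{lm:parity} and the long exact sequence. Since $u_V$ respects Hodge structures, $\cK_\lambda$ satisfies the first two conditions in the definition of a model.

\emph{Step 2: $u_V(f)=0$ if and only if $\ell\circ f=0$.} By adjunction, $\Hom^\bullet(\cI(V),\cK_\lambda)$ is dual to $H^\bullet(X_\lambda,\IC(V)|_{X_\lambda})$. The compactly supported cohomology of $\IC(V)$ on any locally closed union of orbits lies in degrees congruent to $d$. Hence the restriction map $V=H^\bullet(\Gr,\IC(V))\to H^\bullet(X_\lambda,\IC(V)|_{X_\lambda})$ is surjective. We obtain an embedding
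\[
    \Hom^\bullet(\cI(V),\cK_\lambda)\hookrightarrow V^*,
\]
functorial in $V\in\mathcal C$. For $V=V_\lambda$ it takes $u$ to a non-zero functional on the part of degree $d$, which is the highest weight line. Thus it takes $u_V(f)$ to a non-zero multiple of $\ell\circ f$.

\emph{Step 3: $\tau_V(f)=0$ if and only if $\ell\circ f=0$.} We may view $\tau_V(f)$ as a $\check G$-invariant section of $V^*\otimes\cO(\lambda)$ on $Y_\cN$. The evaluation of $V_\lambda=H^0(\cB,\cO(\lambda))$ at the base point of $\cB$ is $\ell$. So the value of $\tau_V(f)$ at $[1,e]$ is $\ell\circ f$. The claim follows from Proposition~\ref{pr:M}(i).

\emph{Step 4.} The previous steps show that $\cK_\lambda$ is a model of the image $M'$ of $\tau$. By Lemma~\ref{lm:parity}, \eqref{eq:costalkK}, and Proposition~\ref{pr:identity},
\[
    \ch M'=\Bigl(\sum_{\nu\le\lambda}q^{\hgt(\lambda-\nu)}P_\nu\Bigr)\ch A=\ch M_\lambda.
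\]
Therefore $M'=M_\lambda$.
\end{proof}

\subsection{Lifting a minimal resolution}
\begin{proposition}\label{pr:lift}
Let $\cF$ be a model of $M$. Assume that $M$ has a finite minimal free resolution with finitely generated terms $F_p=\bigoplus_jT_{p,j}\otimes A\{j\}$. Then
\[
    \gr^W_{d+2j}\cH^k(\cF)\simeq\cI(T_{2j-k,j})(-j),\qquad\gr^W_{d+2j+1}\cH^k(\cF)=0,
\]
where $T_{p,j}:=0$ for $p<0$.
\end{proposition}
\begin{proof}
Put $\cP_p:=\bigoplus_j\cI(T_{p,j})(-j)[-2j]$. This is a model of $F_p$. Let $M^{(0)}:=M$ and let $M^{(p+1)}$ be the kernel of $F_p\to M^{(p)}$. Starting from $\cF_0:=\cF$, we construct models $\cF_p$ of $M^{(p)}$ and distinguished triangles
\begin{equation}\label{eq:triangle}
    \cF_{p+1}\to\cP_p\to\cF_p\xrightarrow{+1}.
\end{equation}

Assume that $\cF_p$ has been constructed. The surjection $F_p\to M^{(p)}$ is given by elements of the spaces $\Hom_{\check G}(T_{p,j},M^{(p)}_j)\simeq\Hom^{2j}(\cI(T_{p,j}),\cF_p)$. By Lemma~\ref{lm:Hodge}(i) they lift to a morphism of Hodge complexes $\cP_p\to\cF_p$. Complete it to a triangle~\eqref{eq:triangle}. By Yoneda's lemma, this morphism induces the given surjection of functors on $\mathcal C$. Hence $\Hom^\bullet(\cI(V),\cF_{p+1})$ is the kernel of
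\[
    \Hom^\bullet(\cI(V),\cP_p)\to\Hom^\bullet(\cI(V),\cF_p),
\]
both as a functor and as a Hodge structure. Thus $\cF_{p+1}$ is a model of $M^{(p+1)}$.

For $p\gg0$ we have $\Hom^\bullet(\IC_\mu,\cF_p)=0$ for all $\mu$. The sheaves $\IC_\mu$ generate our triangulated category of constructible complexes, so $\cF_p=0$.

The composition $\cP_{p+1}\to\cF_{p+1}\to\cP_p$ corresponds, via~\eqref{eq:Ginzburg} and~\eqref{eq:Kostant}, to the differential $F_{p+1}\to F_p$. The map it induces on $\cH^{2j}$ is given by the degree zero component $T_{p+1,j}\to T_{p,j}$ of this differential. It vanishes because the resolution is minimal.

Fix $j$ and consider the cohomological functor $E^k:=\gr^W_{d+2j}\cH^k$. The module $\cH^{2n}(\cP_p)$ is pure of weight $d+2n$. So $E^k(\cP_p)=0$ for $k\ne2j$, while $E^{2j}(\cP_p)=\cI(T_{p,j})(-j)$. We claim that
\[
    E^k(\cF_p)=0\text{ for }k>2j,\qquad E^{2j}(\cP_p)\xrightarrow{\simeq}E^{2j}(\cF_p).
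\]
Use descending induction on $p$. By the claim for $p+1$ and the previous paragraph, the map $E^{2j}(\cF_{p+1})\to E^{2j}(\cP_p)$ is zero. The long exact sequence of~\eqref{eq:triangle} now gives the claim for $p$. It also gives $E^k(\cF_p)\simeq E^{k+1}(\cF_{p+1})$ for $k<2j$. Therefore, for $k\le2j$,
\[
    E^k(\cF)\simeq E^{2j}(\cF_{2j-k})\simeq\cI(T_{2j-k,j})(-j).
\]
Finally, the functor $\gr^W_{d+2j+1}\cH^\bullet$ vanishes on every $\cP_p$, hence on $\cF$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
The first statement follows from Propositions~\ref{pr:M}(ii), \ref{pr:model}, and~\ref{pr:lift}, because
\[
    T_{2j-k,j}=H^{k-j}(\cB,\wedge^j\cE\otimes\cO(\lambda)).
\]
By Lemma~\ref{lm:Hodge}(iii) we can write $\cH^k(\cK_\lambda)\simeq\bigoplus_\mu H_\mu\otimes\cI_\mu$. The spaces $H_\mu\otimes\C$ and $\gr^WH_\mu\otimes\C$ have the same Hodge numbers, so they are isomorphic as vector spaces with Hodge filtrations. Thus $\cH^k(\cK_\lambda)$ and $\gr^W\cH^k(\cK_\lambda)$ have isomorphic underlying filtered $\mathcal D_Z$-modules. The second statement now follows from~\eqref{eq:loccoh}.\qed

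\section{Explicit formulas}\label{sect:explicit}
We will use the following bound. If $\xi$ is a weight of $V_\rho$ and $\beta^\vee$ is a coroot, then
\begin{equation}\label{eq:bound}
    |\langle\xi,\beta^\vee\rangle|\le h-1.
\end{equation}
Indeed, $\xi$ lies in the convex hull of $W\rho$, and the highest coroot has height $h-1$.

\subsection{Reduction to a Levi subgroup}
Put $\Theta:=\{\alpha\in\Pi\mid\lambda_\alpha<h\}$. Let $P\supset B$ be the parabolic subgroup whose Levi factor $L\supset T$ has simple roots $\Theta$. Let $W_L$ be the Weyl group of $L$, let $\fl$ be its Lie algebra, and put $B_L:=B\cap L$.

\begin{lemma}\label{lm:Levi}
The highest weights of the $L$-module $H^i(P/B,\wedge^j\cE\otimes\cO(\lambda))$ are dominant for $\check G$. The multiplicity of the highest weight $\mu$ is $n_{i,j}(\lambda,\mu)$.
\end{lemma}
\begin{proof}
The bundle $\wedge^j\cE\otimes\cO(\lambda)$ is filtered by the line bundles $\cO(\lambda-\Sigma_J)$ with $J\subset\Psi$, $|J|=j$. By Bott's theorem, each highest weight has the form $\mu=w(\lambda+\xi)-\rho$, where $w\in W_L$ and $\xi$ is a weight of $V_\rho$. For $\alpha\in\Pi-\Theta$, the coroot $w^{-1}\alpha^\vee$ is positive and involves $\alpha^\vee$. So~\eqref{eq:bound} gives
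\[
    \langle\mu,\alpha^\vee\rangle\ge\lambda_\alpha-(h-1)-1\ge0.
\]
Thus the higher direct images of $\wedge^j\cE\otimes\cO(\lambda)$ on $\check G/P$ are filtered by irreducible bundles with dominant highest weights $\mu$. Such a bundle has $H^0=V_\mu$ and no higher cohomology. The lemma follows from the Leray spectral sequence.
\end{proof}

\subsection{Proof of Theorem~\ref{th:explicit}}
(i) The bundle $\wedge^\bullet\cE\otimes\cO(\lambda)$ is filtered by $2^{N-r}$ line bundles. The total cohomology of each of them is irreducible or zero, which bounds the length. We have $T_{p,j}=0$ for $p<0$ by Proposition~\ref{pr:M}(ii). We have $T_{0,j}=0$ for $j>0$ because $\tau$ is surjective. This is the required vanishing.

(ii) Let $J\subset\Psi$ and $\alpha\in\Pi$. Since $\alpha\notin J$, the weight $\rho-\Sigma_J-\alpha$ occurs in $V_\rho$. By~\eqref{eq:bound} we get $\langle\rho-\Sigma_J,\alpha^\vee\rangle\ge3-h$. Hence $\lambda-\Sigma_J+\rho$ is dominant, and $\cO(\lambda-\Sigma_J)$ has no higher cohomology. It follows that $\wedge^j\cE\otimes\cO(\lambda)$ has no higher cohomology, and that its space of sections is the sum of the $V_{\lambda-\Sigma_J}$ with $|J|=j$ and $\lambda-\Sigma_J$ dominant. It remains to apply Theorem~\ref{th:main}.

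(iii) Two dominant weights with the same numbers $\min(\lambda_\alpha,h)$ give the same $P$ and differ by a character of $P$. So the statement follows from Lemma~\ref{lm:Levi}.\qed

\subsection{Two lemmas on $Y_P$}
Note that $Y_P=L\times^{B_L}\sH$.

\begin{lemma}\label{lm:finite}
If $\Theta\ne\Pi$, then $Y_P\to\fg$ is generically finite onto its image.
\end{lemma}
\begin{proof}
It suffices to show that $[1,e]$ is isolated in its fiber. Let $U_L^+$ be the maximal unipotent subgroup of $L$ with positive roots, viewed as an open cell in $L/B_L$. For $g\in U_L^+$ we have $\Ad(g^{-1})e\in e+\sum_{\beta\in\Psi}\fg_\beta$. This element lies in $\sH$ only if it is equal to $e$. So we need to show that no non-zero $y\in\mathrm{Lie}\,U_L^+$ commutes with~$e$.

Let $\Theta'\subset\Theta$ be the union of the supports of the roots occurring in $y$. The Dynkin diagram is connected, so some $\alpha\in\Pi-\Theta'$ is adjacent to $\Theta'$. Then $\langle\beta,\alpha^\vee\rangle<0$ for some root $\beta$ occurring in $y$, and therefore $[e_\alpha,y]\ne0$. But $[e_\alpha,y]$ is the sum of the components of $[e,y]$ along the roots involving $\alpha$. Thus $[e,y]\ne0$.
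\end{proof}

For $\gamma=\sum\gamma_\alpha\alpha\in\pos$ put $s^\gamma:=\prod s_\alpha^{\gamma_\alpha}$. This is a section of $\cO(\gamma)$ of degree $\hgt\gamma$.

\begin{lemma}\label{lm:degree}
For any weight $\mu$, the least degree of a non-zero homogeneous section of $\cO(\mu)$ on $Y_P$ is
\[
    \min\{\hgt\gamma\mid\gamma\in\pos,\ \mu-\gamma\text{ is dominant for }L\}.
\]
\end{lemma}
\begin{proof}
If $\mu-\gamma$ is dominant for $L$, then $\cO(\mu-\gamma)$ has a non-zero section on $L/B_L$. Multiplying by $s^\gamma$, we get a section of $\cO(\mu)$ of degree $\hgt\gamma$.

For the converse, note that the nilradical of $\mathrm{Lie}\,P$ is an $L$-module and a direct summand of the $B_L$-module $\sH$. Hence $Y_P$ is the product of this vector space with
\[
    Y':=L\times^{B_L}\Bigl((\sH\cap\fl)\oplus\bigoplus_{\alpha\in\Pi-\Theta}\fg_\alpha\Bigr),
\]
and we may replace $Y_P$ by $Y'$. Let $f\ne0$ be a section of $\cO(\mu)$ on $Y'$ of degree~$n$. The common zero locus of the sections $s_\alpha$ is the subbundle $Y'':=L\times^{B_L}(\fb\cap\fl)$. Let $m$ be the order of vanishing of $f$ along $Y''$. Since $f$ is a polynomial of degree $n$ on the fibers of $Y'\to L/B_L$, we have $m\le n$.

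The projection $\fg\to\fl$ gives an $L$-equivariant morphism $\pi\colon Y'\to\fl$. Its restriction to $Y''$ is the Grothendieck--Springer map, which is \'etale over the regular semisimple locus. So at a point $z\in Y''$ over this locus, the functions $\pi$ and $s_\alpha$, $\alpha\in\Pi$, are local coordinates on $Y'$. For general $z$, the restriction of $f$ to the fiber of $\pi$ through $z$ therefore has order exactly $m$ at $z$. Translating $f$ and $z$ by an element of $L$, we may assume that $z=[1,y]$, where $y\in\ft$ is regular in $\fl$.

The fiber $F:=\pi^{-1}(y)$ is the total space of a vector bundle over the Hessenberg variety
\[
    \{gB_L\in L/B_L\mid\Ad(g^{-1})y\in\sH\cap\fl\}.
\]
By~\cite{DPS} this is the toric variety of the Weyl chambers of $L$. In particular, $F$ is smooth and connected. The torus $T$ acts on $F$ and fixes the points $z_w:=[\dot w,w^{-1}y]$, $w\in W_L$. Trivialize the line bundles near $z_w$ by $T$-eigenvectors. Then the $s_\alpha$ become local coordinates on $F$ of weights $-w\alpha$. In the Taylor expansion of a section of $\cO(\mu)$ at $z_w$, the monomial $s^\gamma$ has weight $w(\mu-\gamma)$.

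Looking at $z_1=z$, we see that $f|_F$ has a non-zero component of some weight $\nu$ with $\hgt(\mu-\nu)=m$. As $F$ is smooth and connected, this component has a non-zero expansion at every $z_w$. Hence $\mu-w^{-1}\nu\in\pos$ for all $w\in W_L$. Choose $w$ so that $w^{-1}\nu$ is dominant for $L$, and put $\gamma:=\mu-w^{-1}\nu$. Since $w^{-1}\nu\ge\nu$, we get $\hgt\gamma\le m\le n$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:lcd}}
Now $\Theta=\{\alpha\mid\lambda_\alpha=0\}\ne\Pi$, the weight $\lambda$ is a character of $P$, and $\dim P/B=N_\lambda$. By Theorem~\ref{th:main} and Lemma~\ref{lm:Levi},
\[
    \lcdef(X_\lambda)=\max\{i+j\mid H^i(P/B,\wedge^j\cE)\ne0\}.
\]
We have $\det\cE^*=\cO(2\rho-\sigma)$. So Serre duality on $P/B$ turns this into
\begin{equation}\label{eq:Serre}
    \lcdef(X_\lambda)=N_\lambda+N-r-\min\{i+j\mid H^i(P/B,\wedge^j\cE\otimes\cO(-\sigma))\ne0\}.
\end{equation}

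Recall that $\cO(-\sigma)$ is the canonical bundle of $Y_P$. By Lemma~\ref{lm:finite} and the Grauert--Riemenschneider theorem, it has no higher cohomology. By the same lemma, the module $\Omega:=\Gamma(Y_P,\cO(-\sigma))$ is non-zero. By Lemma~\ref{lm:degree}, with $\beta=\sigma+\gamma$, its lowest degree is $b_\lambda-r$.

According to Lemma~\ref{lm:Koszul}, the minimum in~\eqref{eq:Serre} is the least value of $2j-p$ for which $\Tor_p^R(\Omega,\Q)_j\ne0$. For such $p$ and $j$ we have $j\ge b_\lambda-r+p$, so $2j-p\ge2(b_\lambda-r)$. Equality is attained at $p=0$. Thus
\[
    \lcdef(X_\lambda)=N_\lambda+N-r-2(b_\lambda-r),
\]
which is the required formula.\qed

\subsection{Lyubeznik numbers}
For a closed point $z\in X_\lambda$, the Lyubeznik number $\ell_{a,b}(z)$ is the length of the $\mathcal D_Z$-module $\cH^a_z\cH^{\dim Z-b}_{X_\lambda}(\cO_Z)$. It depends only on the local ring of $X_\lambda$ at $z$; see~\cite{Lyu}.

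\begin{proposition}
For $z\in\Gr^\nu\subset X_\lambda$ we have
\[
    \sum_a\ell_{a,d-k}(z)\,q^a=q^{d_\nu}\sum_{i+j=k}\ \sum_{\mu\ge\nu}n_{i,j}(\lambda,\mu)\,m_\mu^\nu(q^2).
\]
\end{proposition}
\begin{proof}
Let $\iota$ be the embedding of $z$. By the Riemann--Hilbert correspondence, $\ell_{a,d-k}(z)=\dim H^a(\iota^!\cH^k(\cK_\lambda))$. By~\eqref{eq:costalkIC}, the Poincar\'e polynomial of $\iota^!\IC_\mu$ is $q^{d_\nu}m_\mu^\nu(q^2)$. It remains to apply Theorem~\ref{th:main}.
\end{proof}

\subsection{Symplectic lattices}
We finish with a family of coweights on the walls for which the answer is in closed form with no restriction on their size. Let $G=\mathrm{PSp}_{2g}$, so that $\check G=\mathrm{Spin}_{2g+1}$. Let $\lambda=(m/2,\dots,m/2)$ with $m\in\Z_{\ge0}$. Then $X_\lambda$ parameterizes the lattices $\mathcal L\subset\C[[t]]^{2g}$ whose symplectic dual is $t^{-m}\mathcal L$.

Let $S\subset\{1,\dots,g-1\}$. For $0\le a\le g-1$ put $y_a:=\frac{m+1}2-a$ if $a\in S$, and $y_a:=\frac{m+1}2+a$ otherwise. Call $S$ \emph{regular} if $y_a+y_b\ne0$ for all $a\le b$. In this case put
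\[
    j(S):=\sum_{a\in S}a,\qquad i(S):=\#\{a\le b\mid y_a+y_b<0\},
\]
and let $\mu(S)+\rho$ be the decreasing rearrangement of the numbers $|y_a|$.

\begin{proposition}
We have $\gr^W\cH^k(\cK_\lambda)\simeq\bigoplus_S\cI_{\mu(S)}(-j(S))$, where $S$ runs over the regular subsets with $i(S)+j(S)=k$.
\end{proposition}
\begin{proof}
Grade $\fg=\fg_{-2}\oplus\dots\oplus\fg_2$ by the coefficient of the short simple root. Then $\fg_0=\mathfrak{gl}_g$, the module $\fg_1$ is its standard representation, and $\fg_2=\wedge^2\fg_1$. Let $P'$ be the parabolic subgroup with Lie algebra $\fg_{\le0}$. Consider the proper morphism $Y\to\check G\times^{P'}\fg_{\le1}$.

Take a point of $\fg_{\le1}$ with components $\xi\in\fg_0$ and $v\in\fg_1$. The fiber over it consists of the complete flags $F_\bullet$ in $\fg_1$ with $v\in F_1$ and $\xi F_a\subset F_{a+1}$. If $v$ is cyclic for $\xi$, this is a single point. So the morphism is birational. Both varieties are smooth, so $\cO(\lambda)$ has the same cohomology on them. Computing $\Tor$ from the two Koszul complexes as in Lemma~\ref{lm:Koszul}, we get
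\[
    H^i(\cB,\wedge^j\cE\otimes\cO(\lambda))\simeq H^i(\check G/P',\wedge^j\cE'\otimes\cO(\lambda)),
\]
where $\cE':=\check G\times^{P'}(\fg/\fg_{\le1})^*$.

The unipotent radical of $P'$ acts trivially on $\fg/\fg_{\le1}$. By the classical decomposition of the exterior algebra of $\wedge^2$ (see~\cite[Sect.~2.3]{Wey}), the bundle $\wedge^j\cE'$ is a sum of irreducible bundles indexed by the subsets $S$ with $j(S)=j$. If $\kappa$ is the highest weight of the summand indexed by $S$, then $\lambda+\kappa+\rho$ is the decreasing rearrangement of the numbers $y_a$. Now apply Bott's theorem and Theorem~\ref{th:main}.
\end{proof}

For example, take $g=3$ and $m=2$. Then the non-zero modules are
\[
    \cH^0(\cK_\lambda)\simeq\cI_{(1,1,1)},\qquad\cH^1(\cK_\lambda)\simeq\cI_{(1,0,0)}(-1),\qquad\cH^3(\cK_\lambda)\simeq\cI_0(-2).
\]

\begin{thebibliography}{Per26b}
\bibitem[AR]{AR} P.~Achar and L.~Rider, \emph{Parity sheaves on the affine Grassmannian and the Mirkovi\'c--Vilonen conjecture}, Acta Math. \textbf{215} (2015).
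\bibitem[ABG]{ABG} S.~Arkhipov, R.~Bezrukavnikov, and V.~Ginzburg, \emph{Quantum groups, the loop Grassmannian, and the Springer resolution}, J. Amer. Math. Soc. \textbf{17} (2004).
\bibitem[BF]{BF} R.~Bezrukavnikov and M.~Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. \textbf{8} (2008).
\bibitem[DPS]{DPS} F.~De Mari, C.~Procesi, and M.~Shayman, \emph{Hessenberg varieties}, Trans. Amer. Math. Soc. \textbf{332} (1992).
\bibitem[Fed]{Fed} R.~Fedorov, \emph{Satake equivalence for Hodge modules on affine Grassmannians}, arXiv preprint (2021).
\bibitem[Gin91]{Gin91} V.~Ginzburg, \emph{Perverse sheaves and $\C^*$-actions}, J. Amer. Math. Soc. \textbf{4} (1991).
\bibitem[Gin95]{Gin95} V.~Ginzburg, \emph{Perverse sheaves on a loop group and Langlands' duality}, arXiv:alg-geom/9511007.
\bibitem[Kat]{Kat} S.~Kato, \emph{Spherical functions and a $q$-analogue of Kostant's weight multiplicity formula}, Invent. Math. \textbf{66} (1982).
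\bibitem[KMM]{KMM} Y.~Kawamata, K.~Matsuda, and K.~Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. \textbf{10} (1987).
\bibitem[Kos63]{Kos63} B.~Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. \textbf{85} (1963).
\bibitem[Kos78]{Kos78} B.~Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. \textbf{48} (1978).
\bibitem[LPP]{LPP} N.~Libedinsky, L.~Patimo, and D.~Plaza, \emph{Pre-canonical bases on affine Hecke algebras}, Adv. Math. \textbf{399} (2022).
\bibitem[LR]{LR} A.~L\H orincz and C.~Raicu, \emph{Iterated local cohomology groups and Lyubeznik numbers for determinantal rings}, Algebra Number Theory \textbf{14} (2020).
\bibitem[Lus]{Lus} G.~Lusztig, \emph{Singularities, character formulas, and a $q$-analog of weight multiplicities}, Ast\'erisque \textbf{101--102} (1983).
\bibitem[Lyu]{Lyu} G.~Lyubeznik, \emph{Finiteness properties of local cohomology modules (an application of $D$-modules to commutative algebra)}, Invent. Math. \textbf{113} (1993).
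\bibitem[Mac]{Mac} I.~G.~Macdonald, \emph{Orthogonal polynomials associated with root systems}, S\'em. Lothar. Combin. \textbf{45} (2000).
\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007).
\bibitem[MP]{MP} M.~Musta\c t\u a and M.~Popa, \emph{Hodge filtration on local cohomology, Du Bois complex and local cohomological dimension}, Forum Math. Pi \textbf{10} (2022).
\bibitem[Per24]{Per24} M.~Perlman, \emph{Mixed Hodge structure on local cohomology with support in determinantal varieties}, Int. Math. Res. Not. (2024).
\bibitem[Per26a]{Per26a} M.~Perlman, \emph{Local cohomology with support in Schubert varieties}, Compositio Math. (2026).
\bibitem[Per26b]{Per26b} M.~Perlman, \emph{Local cohomology with Schubert support on compact Hermitian symmetric spaces}, arXiv:2609.22960.
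\bibitem[RW14]{RW14} C.~Raicu and J.~Weyman, \emph{Local cohomology with support in generic determinantal ideals}, Algebra Number Theory \textbf{8} (2014).
\bibitem[RW16]{RW16} C.~Raicu and J.~Weyman, \emph{Local cohomology with support in ideals of symmetric minors and Pfaffians}, J. Lond. Math. Soc. \textbf{94} (2016).
\bibitem[Sai]{Sai} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990).
\bibitem[Wey]{Wey} J.~Weyman, \emph{Cohomology of vector bundles and syzygies}, Cambridge Tracts in Math. \textbf{149}, 2003.
\bibitem[YZ]{YZ} Z.~Yun and X.~Zhu, \emph{Integral homology of loop groups via Langlands dual groups}, Represent. Theory \textbf{15} (2011).
\end{thebibliography}
\end{document}
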